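# The concurrent normals conjecture is false

Claude

*Autonomous unpublished manuscript*

**Abstract.** The concurrent normals conjecture asserts that every convex body in $\mathbb R^n$ contains a point lying on the normals at $2n$ distinct boundary points. We disprove it in every dimension $n\ge46$, by real-analytic bodies arbitrarily close to a ball. We also show that no linear lower bound holds: there are smooth, positively curved convex bodies in $\mathbb R^n$ with at most $14\,n^{\log_3 2}$ normals through every point.

## 1. Introduction

For a convex body $K\subset\mathbb R^n$ with smooth boundary, let $N(K)$ be the supremum, over all points of $\mathbb R^n$, of the number of boundary points whose normal line passes through that point. An ellipsoid with distinct axes has $N(K)=2n$. The following conjecture predicts in particular that $N(K)\ge 2n$ always.

**Concurrent normals conjecture** [2, Problem A3]. *Every convex body in $\mathbb R^n$ has an interior point lying on the normals at $2n$ distinct boundary points.*

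This is a basic counting problem in the bifurcation theory of extremals. Lu [9, Theorem 1.9] shows that, for a fibrewise strictly convex Lagrangian, the Euler–Lagrange curves emanating perpendicularly from a submanifold bifurcate exactly at focal points. His theorem leaves open how many solutions with a common endpoint these bifurcations force. For the Lagrangian $|v|^2/2$ and the submanifold $\partial K$, the curves are the normals, and each carries $n-1$ focal points counted with multiplicity. The conjecture says that these bifurcations add up: at some point, the two obvious normals are joined by $n-1$ further pairs.

### Previous results

The conjecture is elementary for $n=2$. Heil [6, 7] proved it for $n=3$, and Pardon [12] proved it for $n=4$ when the boundary is $C^{1,1}$. For centrally symmetric bodies it holds in every dimension, by Kuiper's work on double normals [8].

For general bodies in higher dimensions the known lower bound is six [2]. Martinez-Maure [10] and Grebennikov and Panina [5] located points with six normals more precisely. Polytopes are studied in [11], and Dimitroglou Rizell and Evans [3] recast the conjecture as a Lagrangian intersection problem. It is still stated as a conjecture in [13]. To our knowledge it was undecided for every $n\ge5$.

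### New results

**Theorem A.** *For every $n\ge7$ there are convex bodies $K\subset\mathbb R^n$ with real-analytic, positively curved boundary, arbitrarily $C^\infty$-close to the unit ball, such that*
$$N(K)\le 2n+26-2\Big\lfloor\frac{n-4}{3}\Big\rfloor\le\frac43n+30 .$$
*The same bound holds for all bodies sufficiently $C^\infty$-close to $K$. In particular, the conjecture is false for every $n\ge46$.*

**Theorem B.** *For every $n\ge2$ there are convex bodies $K\subset\mathbb R^n$ with $C^\infty$, positively curved boundary, arbitrarily $C^\infty$-close to the unit ball, such that*
$$N(K)\le14\,n^{\gamma},\qquad \gamma=\log_32=0.6309\ldots$$

Even a single focal point of high multiplicity does not force linearly many solutions.

**Corollary C.** *For every $m\ge9$ there is a smooth closed convex hypersurface in $\mathbb R^{3m+4}$ that has a focal point of multiplicity at least $m$, and at most $28\,m^\gamma$ normals through every point.*

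### The idea

Start with a quadratic form on the sphere having three eigenvalues, each of multiplicity about $n/3$. After subtracting a linear function, it may have three large critical spheres. A small quadratic perturbation splits them into about $2n$ critical points in total.

The two outer spheres coexist only if the linear function lies in a special subspace. We add a term that is uniformly small but steep across one equator. It destroys the middle sphere whenever both outer spheres are present, and it creates only boundedly many other critical points. So at most two of the three spheres ever coexist, which gives Theorem A. Repeating the construction inside each sphere gives Theorem B.

## 2. Preliminaries

### Support functions

For $h\in C^\infty(S^{n-1})$ let $N(h)$ be the supremum, over $y\in\mathbb R^n$, of the number of critical points of $h-\langle y,\cdot\rangle$ on $S^{n-1}$. We use the standard translation of the problem into these terms; see [3, 5].

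For small $s>0$, the function $1+sh$ is the support function of a positively curved convex body $K$, which is real-analytic if $h$ is. The boundary point with outer normal $X$ is $(1+sh(X))X+s\nabla h(X)$, where $\nabla$ is the spherical gradient. Its normal line contains $sy$ exactly when
$$\nabla h(X)=y^T,\qquad\text{where } y^T=y-\langle y,X\rangle X .$$
Hence $N(K)=N(h)$, and it suffices to construct functions $h$.

If $h$ is extended to a neighbourhood of the sphere, with Euclidean gradient $Dh$, the critical points correspond to the solutions $(X,\mu)$ of
$$Dh(X)-\mu X=y,\qquad |X|^2=1. \tag{1}$$
Dividing by $|y|$ gives the following fact.

**(L)** If $h$ ranges over a $C^2$-bounded set, there is $R_0$ such that for $|y|\ge R_0$ the system (1) has exactly two real solutions, both nondegenerate.

### Multiplicities

The *multiplicity* of a zero $p$ of a map $E=(E_1,\dots,E_r)$ in $r$ variables is the dimension of the algebra of germs at $p$ modulo the ideal $(E_1,\dots,E_r)$. For real-analytic $E$, smooth and holomorphic germs give the same number. We use the following standard fact [1, §5].

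**(M)** An isolated zero of a holomorphic map has finite multiplicity $m$. After a small holomorphic perturbation, the nearby zeros have total multiplicity $m$. For $e$ in an open dense subset of a neighbourhood of $0$, the equation $E=e$ has $m$ distinct nearby solutions.

We also need a smooth version. Throughout, $C^\infty$ convergence means uniform convergence of all derivatives on compact sets.

**Lemma 1.** *Let $E$ be smooth, with a zero of finite multiplicity $m$ at $p$, and let $E_k\to E$ in $C^\infty$ near $p$. If $Z_k\subset E_k^{-1}(0)$ and $\sup_{x\in Z_k}|x-p|\to0$, then $\#Z_k\le m$ for large $k$.*

*Proof.* Otherwise pass to a subsequence with $\#Z_k>m$. If it converges fast enough, interpolation with bump functions gives a smooth family $\mathcal E(x,s)$ with $\mathcal E(\cdot,1/k)=E_k$ and $\mathcal E(\cdot,0)=E$.

The germ $(x,s)\mapsto(\mathcal E(x,s),s)$ has the same local algebra as $E$. By the Malgrange preparation theorem [4, Chapter IV], there are functions $f_1,\dots,f_m$ such that every smooth germ at $(p,0)$ has the form $\sum_i A_i(\mathcal E(x,s),s)f_i(x)$.

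Apply this to the finitely many monomials in $x$ of degree at most $m$. On $Z_k\times\{1/k\}$ the coefficients $A_i$ are constant. So for large $k$, the polynomials of degree at most $m$ restrict to a space of functions on $Z_k$ of dimension at most $m$. But these polynomials take arbitrary values on any $m+1$ points. ∎

One computation will recur. If $P\not\equiv0$ is holomorphic near $0$, then the solutions with $\nu=0$ of the scalar system
$$\nu z=0,\qquad z^2=P(\nu) \tag{2}$$
have total multiplicity $2+d$, where $d=\operatorname{ord}_0P$. Indeed, for $d=0$ there are two simple solutions. For $d>0$ the local algebra at the origin has basis $1,z,\nu,\dots,\nu^d$.

The next lemma is a version of the classical equation for the normals to a quadric.

**Lemma 2.** *Let $P$ be holomorphic on a disc, let $\varepsilon>0$ and $w\in\mathbb C^a$, and suppose that*
$$\Delta(\nu)=\prod_{l=1}^a(\nu+\varepsilon l)^2\cdot\Big(P(\nu)-\sum_{l=1}^a\frac{w_l^2}{(\nu+\varepsilon l)^2}\Big)$$
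*is not identically zero. Then the complex solutions with $\nu=\nu_0$ of*
$$(\nu+\varepsilon l)z_l=w_l\quad(1\le l\le a),\qquad \sum_l z_l^2=P(\nu)$$
*have total multiplicity $\operatorname{ord}_{\nu_0}\Delta$.*

*Proof.* If $\nu_0+\varepsilon l\ne0$ for all $l$, eliminate all the $z_l$. If $\nu_0=-\varepsilon l$ and $w_l\ne0$, there is no solution and $\Delta(\nu_0)\ne0$. If $\nu_0=-\varepsilon l$ and $w_l=0$, eliminate the other coordinates of $z$ and use (2). ∎

## 3. The model

Let $n=4+a_1+a_2+a_3$ with all $a_j\ge1$. Write
$$X=(\eta,u_1,u_2,u_3),\qquad u_j=(\xi_j,z_j)\in\mathbb R\times\mathbb R^{a_j},$$
and correspondingly $y=(\theta,(b_1,w_1),(b_2,w_2),(b_3,w_3))$. For $0<\delta\le1/3$ and $c>0$, put
$$H(\eta)=\frac{3\delta^2\eta}{\delta^2+\eta^2},\qquad (H_1,H_2,H_3)=(-1,H,1),\qquad (c_1,c_2,c_3)=(c,1,c),$$
and define
$$h_0(X)=\sum_{j=1}^3\Big(\tfrac12H_j(\eta)|u_j|^2+c_j\,\eta\,\xi_j\Big).$$
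For real $\eta$ we have $|H|\le\frac32\delta$, so the three numbers $H_j(\eta)$ are distinct. For $h_0$, the system (1) reads
$$
\begin{aligned}
\textstyle\sum_j c_j\xi_j+\tfrac12H'(\eta)|u_2|^2-\mu\eta&=\theta, &&(\mathrm a)\\
(H_j(\eta)-\mu)\,\xi_j+c_j\eta&=b_j, &&(\mathrm b_j)\\
(H_j(\eta)-\mu)\,z_j&=w_j, &&(\mathrm c_j)\\
\textstyle\eta^2+\sum_j|u_j|^2&=1. &&(\mathrm d)
\end{aligned}
$$
We call this system (S). A real solution is *$j$-resonant* if $\mu=H_j(\eta)$. This can hold for at most one $j$, and it forces $w_j=0$.

### 3.1. At most one sphere of each type

Fix $j$. Let $Y$ denote the coordinates of $X$ other than $z_j$, and replace $\mu$ by the variable $\nu=H_j(\eta)-\mu$. The equations other than $(\mathrm c_j)$ involve $z_j$ only through $t=|z_j|^2$. Regarded as equations in $(Y,t,\nu)$, with $t\in\mathbb R$, they form the *reduced equations*.

**Lemma 3.** *For $\nu=0$ the reduced equations have exactly one real solution $(Y,t)$. Their Jacobian with respect to $(Y,t)$ is invertible there.*

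*Proof.* Use $\xi_j^2+t$ as a variable in place of $t$. At $\nu=0$ the system is triangular:

- $(\mathrm b_j)$ determines $\eta$;
- $(\mathrm b_i)$ and $(\mathrm c_i)$ then determine $u_i$ for $i\ne j$;
- (d) then determines $\xi_j^2+t$;
- (a) then determines $\xi_j$.

The diagonal coefficients are $c_j$, $H_i-H_j$, $1$ and $c_j$, all nonzero. ∎

By the implicit function theorem, the reduced equations locally give $Y$ and $t$ as analytic functions of $\nu$. Write $t=P(\nu)$.

The $j$-resonant solutions, if there are any, therefore form a single sphere $|z_j|^2=P(0)$ on which $Y$ is constant. We call it the *$j$-resonant sphere*, allowing radius zero. Near it, (S) is equivalent to
$$\nu z_j=0,\qquad |z_j|^2=P(\nu).$$
Define the *weight* of this sphere to be $2+\operatorname{ord}_0P$. The *weight* of a nonresonant real solution is its multiplicity.

### 3.2. The three spheres never coexist

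This is the key property of the model.

**Lemma 4.** *If $\delta$ is sufficiently small, and then $c$ is sufficiently small, there is no $y\in\mathbb R^n$ for which (S) has resonant solutions of all three types.*

*Proof.* Direct calculation gives, for real $\eta$,
$$-\tfrac38\le H'\le3,\qquad |H|,\ |\eta H'|\le\tfrac32\delta,\qquad |\eta H|,\ |\eta^2H'|\le3\delta^2. \tag{3}$$

Fix $\delta$, and suppose that such a $y$ exists for each term of a sequence $c\to0$. A $j$-resonant solution gives $w_j=0$ and $|b_j|\le c_j$. All three solutions have $|X|=1$ and $|\mu|\le1$. Passing to a limit, we obtain three resonant solutions of (S) with $c=0$, for a parameter satisfying
$$w_1=w_2=w_3=0,\qquad b_1=b_3=0,\qquad b:=b_2\in[-1,1].$$
We show that this is impossible for small $\delta$. All implied constants below are absolute.

Consider either of the solutions with $\mu=\pm1$. By $(\mathrm c_2)$ it has $z_2=0$. So $(\mathrm b_2)$ and (a) become
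$$(H-\mu)\xi_2+\eta=b,\qquad \xi_2+\tfrac12H'\xi_2^2-\mu\eta=\theta .$$
Adding $\mu$ times the first equation to the second gives
$$\theta+\mu b=\tfrac12H'\xi_2^2+\mu H\xi_2 .$$
Substitute $\xi_2=(b-\eta)/(H-\mu)$, and use (3) and $|H-\mu|=1+O(\delta)$. If $\eta_\pm$ are the first coordinates of the two solutions, we get
$$\theta\pm b=\tfrac12H'(\eta_\pm)\,b^2+O(\delta|b|+\delta^2). \tag{4}$$
Subtracting the two equations, and using (3) and $|b|\le1$, gives
$$2|b|\le\tfrac{27}{16}|b|+O(\delta|b|+\delta^2).$$
For small $\delta$ this forces $b=O(\delta^2)$. Then (4) gives $\theta=O(\delta^2)$.

Now consider the 2-resonant solution. It has $\eta=b$ and $u_1=u_3=0$, so $|u_2|^2=1-b^2$. Since $b/\delta=O(\delta)$, we have $H'(b)=3+O(\delta^2)$. Equation (a) gives
$$\theta=\xi_2+\tfrac12H'(b)(1-b^2)-bH(b)\ \ge\ -1+\tfrac32-O(\delta^2).$$
This contradicts $\theta=O(\delta^2)$. ∎

From now on, fix $\delta$ and $c>0$ as in Lemma 4.

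### 3.3. A bound independent of the dimension

**Lemma 5.** *For every $y\in\mathbb R^n$, the weights of the nonresonant real solutions and of the resonant spheres add up to at most $38$. In particular, there are finitely many of them, and all weights are finite.*

*Proof.* **Reduction to $n=7$.** Rotate each $\mathbb R^{a_j}$ so that $w_j$ lies on its first axis. Wherever $\mu\ne H_j$, the remaining components of $(\mathrm c_j)$ say that the remaining components of $z_j$ vanish. Thus the nonresonant solutions, their multiplicities and the functions $P$ are the same as for $a_1=a_2=a_3=1$. In that case, by (2), the weight of a resonant sphere is its total multiplicity.

So let $n=7$. We must show that the real solutions have total multiplicity at most $38$. Complexify (S), reading $|u_j|^2$ as $\xi_j^2+z_j^2$ and requiring $\eta\ne\pm i\delta$. By (M), it suffices to prove:

1. for real $y$, every real solution is isolated among the complex solutions;
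2. for a dense set of $y\in\mathbb C^7$, there are at most $38$ complex solutions.

Here (M) is applied to the map $(X,\mu)\mapsto y$ on the smooth hypersurface (d).

**Proof of 1.** Otherwise an irreducible algebraic curve of solutions passes through a real solution. On this curve $\eta$ is either a real constant or unbounded. In both cases there is a sequence of solutions $(X,\mu)\to\infty$ along which $\eta$ is a real constant or $\eta\to\infty$. Along this sequence the $H_j(\eta)$ tend to three distinct real numbers $\lambda_j$. Put $R=1+|\eta|$. Then $H'(\eta)R^2$ is bounded.

Suppose $\mu\to\infty$ along a subsequence. Then all $u_j=o(R)$, so (d) forces $\eta\equiv\pm1$. But then (a) shows that $\mu$ is bounded, a contradiction. Hence we may assume $\mu\to\mu_\infty\in\mathbb C$.

Choose $j$ so that $\mu_\infty\ne\lambda_i$ for both $i\ne j$. Then $u_i=O(R)$ for $i\ne j$. Equation (d) gives $\xi_j^2+z_j^2=O(R^2)$, and (a) gives $\xi_j=O(R)$. So $X=O(R)$.

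Consequently $\eta\to\infty$, and along a subsequence $X/\eta$ tends to a vector $v=(1,(\bar\xi_j,\bar z_j)_{j=1}^3)$. It satisfies
$$\sum_jc_j\bar\xi_j=\mu_\infty,\qquad c_j+\lambda_j\bar\xi_j=\mu_\infty\bar\xi_j,\qquad \lambda_j\bar z_j=\mu_\infty\bar z_j,\qquad 1+\sum_j(\bar\xi_j^2+\bar z_j^2)=0 .$$
The first three equations say that $v$ is an eigenvector of a real symmetric matrix, so $\mu_\infty$ is real. Since $c_j\ne0$, we have $\mu_\infty\ne\lambda_j$. Therefore $\bar\xi_j$ is real and $\bar z_j=0$. This contradicts the last equation.

**Proof of 2.** Put $Q_j(\eta)=(b_j-c_j\eta)^2+w_j^2$. The equations $H(\eta)=\pm1$ have four roots in all, each simple. Choose $(b_j,w_j)$ so that the roots of each $Q_j$ are simple and avoid these four points, as well as $\pm1$ and $\pm i\delta$. Such choices are dense.

Then $w_j\ne0$, so $\mu\ne H_j(\eta)$ at every solution. Eliminating the $u_j$ turns (S) into the equation $\Theta=\theta$ on the plane curve $\Gamma$, where
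$$\Gamma:\ \sum_j\frac{Q_j}{(H_j-\mu)^2}=1-\eta^2,\qquad \Theta=\sum_j\frac{c_j(b_j-c_j\eta)}{H_j-\mu}+\frac{H'Q_2}{2(H-\mu)^2}-\mu\eta .$$
For all but finitely many $\theta$, the number of solutions is at most the total pole order of $\Theta$ on the smooth compactification of $\Gamma$. A pole requires $\eta=\infty$, $\eta=\pm i\delta$, $\mu=\infty$ or $\mu=H_j(\eta)$. We go through the cases.

*(i) $\eta=\infty$.* Here $\mu$ tends to a root of
$$\prod_j(\lambda_j-\mu)^2+\sum_jc_j^2\prod_{i\ne j}(\lambda_i-\mu)^2,\qquad (\lambda_1,\lambda_2,\lambda_3)=(-1,0,1).$$
No $\lambda_j$ is a root, so $\Theta=O(\eta)$. The equation of $\Gamma$ has degree six in $\mu$, so $\eta$ has total pole order at most six. The contribution is at most $6$.

*(ii) $\eta=\pm i\delta$.* Here $H$ has a simple pole. If $\mu$ stays bounded, the equation of $\Gamma$ keeps it away from $\pm1$. Then $\Theta$ is bounded, because $H'/H^2$ is bounded. If $\mu\to\infty$, then
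$$Q_2/(H-\mu)^2\to1+\delta^2 .$$
In the coordinates $(\eta,H-\mu)$ this gives two smooth branches parametrised by $\eta$. On each, $\Theta$ has pole order at most two. The contribution is at most $2\cdot2\cdot2=8$.

In the remaining cases $\eta$ is finite and different from $\pm i\delta$.

*(iii) $\mu=\infty$.* Then $\eta=\pm1$. At each of these points there is one smooth branch, with parameter $1/\mu$, and the pole is simple. The contribution is $2$.

*(iv) $\mu=H_j(\eta)$ for exactly one $j$.* Then $Q_j(\eta)=0$, which gives six points in all. With $q=H_j-\mu$, the curve has local equation $Q_j=q^2f$ with $f$ holomorphic. So it is smooth with parameter $q$, and $Q_j/q^2$ is bounded. The pole order is at most one. The contribution is at most $6$.

*(v) $\mu=H(\eta)=H_i$ with $i\in\{1,3\}$.* There are four such points. In the local coordinates $p=H-\mu$ and $q=H_i-\mu$, the curve has equation $Q_2q^2+Q_ip^2=p^2q^2f$ with $f$ holomorphic. It has two smooth branches, and both $p$ and $q$ are parameters on each. The pole order is at most two on each branch. The contribution is at most $4\cdot2\cdot2=16$.

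The total is at most $6+8+2+6+16=38$. ∎

## 4. Proof of Theorem A

Choose $a_1,a_2,a_3$ with sum $n-4$ and minimum $a=\lfloor(n-4)/3\rfloor$. Put
$$h_\varepsilon=h_0+\frac\varepsilon2\sum_{j=1}^3\sum_{l=1}^{a_j}l\,z_{j,l}^2,\qquad M=2n+26-2a .$$
We claim that for small $\varepsilon>0$ and every $y$, the real solutions of (1) for $h_\varepsilon$ have total multiplicity at most $M$.

Suppose this fails for parameters $\varepsilon_k\to0$ and $y_k$. By (L) we may assume $y_k\to y$. The real solutions are uniformly bounded, so they approach the real solution set of (S). For large $k$ they fall into groups, one for each nonresonant solution and one for each resonant sphere.

By (M), the group near a nonresonant solution has total multiplicity at most the weight of that solution.

Consider the group near a $j$-resonant sphere. The perturbation changes only the equations $(\mathrm c_i)$. By Lemma 3 and the analytic implicit function theorem, we can eliminate $Y$ without changing the local algebras. What remains is
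$$(\nu+\varepsilon_kl)z_{j,l}=w^{(k)}_{j,l}\quad(1\le l\le a_j),\qquad |z_j|^2=P_k(\nu).$$
Here $w_j^{(k)}\to0$, and $P_k\to P$ uniformly on a complex disc about $0$. The functions $\Delta_k$ of Lemma 2 converge to $\nu^{2a_j}P(\nu)$. By Hurwitz's theorem, the group has total multiplicity at most $2a_j+\operatorname{ord}_0P$. This is the weight of the sphere plus $2(a_j-1)$.

By Lemma 4 there are at most two resonant spheres. By Lemma 5, the total multiplicity is therefore at most
$$38+2\max_{i\ne j}(a_i+a_j-2)=38+2(n-6-a)=M .$$
This proves the claim. Fix such an $\varepsilon$. Then $h_\varepsilon$ is real-analytic and $N(h_\varepsilon)\le M$.

For stability, suppose that $g_k\to h_\varepsilon$ in $C^\infty(S^{n-1})$ and that $g_k-\langle y_k,\cdot\rangle$ has more than $M$ critical points. By (L) we may assume that $y_k$ converges. Extend $g_k-h_\varepsilon$ homogeneously of degree zero, so that the systems (1) converge in $C^\infty$. Lemma 1 then contradicts the claim.

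Finally, $M\le\frac43n+30$ because $a\ge(n-6)/3$. If $n\ge46$, then $a\ge14$ and $M\le2n-2$. ∎

## 5. Proof of Theorem B

We now split each resonant sphere using a lower-dimensional example in place of a quadratic form. The induction needs a count that survives the small distortions this produces.

Let $n\ge2$. For $g\in C^\infty(S^{n-1})$, $y\in\mathbb R^n$ and $\varphi\in C^\infty(\mathbb R^2)$, let $Z(g,y,\varphi)$ be the set of $X\in S^{n-1}$ such that
$$\nabla g(X)=\varphi\big(g(X),\langle y,X\rangle\big)\,y^T .$$
Define
$$N^*(g)=\sup\ \limsup_{k\to\infty}\ \#Z(g,y_k,\varphi_k),$$
where the supremum is over all convergent sequences $y_k$ and all sequences $\varphi_k\to1$ in $C^\infty$. Clearly $2\le N(g)\le N^*(g)$. Let $A(n)$ be the minimum of $N^*(g)$ over all $g\in C^\infty(S^{n-1})$.

For $g=\frac12\sum_l lX_l^2$, Lemma 2 with $P=1$ shows that the solutions of (1) have total multiplicity at most $2n$. Lemma 1 then gives
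$$A(n)\le2n. \tag{5}$$

**Proposition 6.** *If $a_1,a_2,a_3\ge2$, then*
$$A(4+a_1+a_2+a_3)\le38+2\max_jA(a_j).$$

*Proof.* Put $A=\max_jA(a_j)$, and choose $g_j\in C^\infty(S^{a_j-1})$ with $N^*(g_j)\le A$. Define
$$\chi(t)=e^{-1/t},\qquad F_j(z)=|z|\,\chi(|z|^2)\,g_j(z/|z|),\qquad F_j(0)=0 .$$
Each $F_j$ is smooth on $\mathbb R^{a_j}$. As $z\to0$, all its derivatives vanish faster than every power of $|z|$. In this section put
$$h_\varepsilon=h_0+\varepsilon\sum_jF_j(z_j).$$
We show that $N^*(h_\varepsilon)\le38+2A$ for some $\varepsilon\in(0,1]$.

**Step 1: localisation.** Suppose not. For each $\varepsilon$, take sequences witnessing $N^*(h_\varepsilon)>38+2A$. By (L) and Lemma 1, their limiting vectors $y$ are bounded independently of $\varepsilon$. A diagonal choice gives $\varepsilon_k\to0$, $y_k\to y$ and $\varphi_k\to1$ such that the system
$$Dh_{\varepsilon_k}(X)-\mu X=\sigma y_k,\qquad |X|^2=1,\qquad \sigma=\varphi_k\big(h_{\varepsilon_k}(X),\langle y_k,X\rangle\big) \tag{6}$$
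has more than $38+2A$ solutions $(X,\mu,\sigma)$ for every $k$. We pass to subsequences freely.

The systems (6) converge in $C^\infty$ to (S) together with the equation $\sigma=1$. As in Section 4, their solutions fall into groups. By Lemma 1, the size of the group near a nonresonant solution is at most its weight. We will prove:

$(*)$ *The size of the group near a resonant sphere is at most the weight of that sphere plus $A$.*

Lemmas 4 and 5 then bound the total by $38+2A$, which is the required contradiction.

**Step 2: reduction to one block.** Fix a $j$-resonant sphere. Write $z=z_j$, $F=F_j$, $g=g_j$ and $\varepsilon=\varepsilon_k$. Let $w$ be the $z_j$-component of $y_k$, so that $w\to0$.

Apart from the $z$-component of its first equation, the system (6) involves $z$ only through
$$t=|z|^2,\qquad p=\varepsilon F(z),\qquad q=\langle w,z\rangle .$$
Treat $(\nu,p,q)$ as independent parameters. By Lemma 3 and the implicit function theorem, these other equations determine $(Y,t,\sigma)$ as smooth functions on a fixed neighbourhood of $0\in\mathbb R^3$. Write
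$$t=P_k(\nu,p,q),\qquad \sigma=\Sigma_k(\nu,p,q).$$
Then $P_k\to P(\nu)$ and $\Sigma_k\to1$ in $C^\infty$.

Each solution in our group is determined by $(z,\nu)$, and satisfies
$$\nu z+\varepsilon DF(z)=\Sigma_k\,w,\qquad |z|^2=P_k, \tag{7}$$
where $P_k$ and $\Sigma_k$ are evaluated at $(\nu,\varepsilon F(z),\langle w,z\rangle)$. Uniformly over the group, $\nu\to0$ and $t\to P(0)$.

Call a solution *outer* if $|\nu|\ge t^6$, and *inner* otherwise.

**Step 3: the number of outer solutions is at most the weight.** If $P(0)>0$, there are no outer solutions for large $k$. So suppose $P(0)=0$.

Choose $\omega\in C^\infty(\mathbb R)$ with $\omega(s)=1/s$ for $|s|\ge1$, and put
$$G(z,\nu)=\omega\big(\nu/|z|^{12}\big)\,|z|^{-12}DF(z),\qquad G(0,\nu)=0 .$$
All derivatives of $\omega$ are bounded, and $F$ vanishes to infinite order at $0$. Hence $G$ is smooth. At every outer solution, including any with $z=0$, we have $DF(z)=\nu G(z,\nu)$.

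The change of variables
$$(z,\nu)\mapsto(\tilde z,\nu),\qquad \tilde z=z+\varepsilon G(z,\nu),$$
tends to the identity in $C^\infty$. For large $k$ it is therefore a diffeomorphism on a fixed neighbourhood of the origin. An outer solution satisfies $\nu\tilde z=\Sigma_kw$.

Write $w=|w|e_k$, with unit vectors $e_k$ that converge. Then $\tilde z=\rho e_k$ for some $\rho\in\mathbb R$. This also holds if $\nu=0$, since an outer solution then has $z=0$.

Thus an outer solution is determined by $(\rho,\nu)$. In these two variables, the equations $\nu\rho=\Sigma_k|w|$ and $|z|^2=P_k$ converge in $C^\infty$ to
$$\nu\rho=0,\qquad \rho^2=P(\nu).$$
By (2) and Lemma 1, there are at most $2+\operatorname{ord}_0P$ outer solutions.

**Step 4: all inner solutions have nearly the same radius.** We may assume that inner solutions exist for every $k$. Put $t_k=P_k(0,0,0)$. We claim that there are numbers $\kappa=\kappa_k\to0$ with $0<\kappa\le t_k$ such that, uniformly over inner solutions,
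$$|t-t_k|+|\nu|+|w|+\varepsilon\chi(t_k)=O(\kappa^6). \tag{8}$$

If $P(0)>0$, the left side tends to zero and $t_k\to P(0)$. So it suffices to let $\kappa$ tend to zero slowly.

If $P(0)=0$, an inner solution has $|\nu|<t^6$. The first equation of (7) then gives $|w|=O(t^6)$. Hence $(\nu,p,q)=O(t^6)$, and the second equation gives $t-t_k=O(t^6)$. Since $t\to0$, it follows that $t_k>0$ and $t/t_k\to1$ uniformly. We may take $\kappa=t_k$.

**Step 5: there are at most $A$ inner solutions.** Write $z=\sqrt t\,u$ with $|u|=1$. The tangential and radial parts of the first equation of (7) are
$$\varepsilon\chi(t)\nabla g(u)=\Sigma_k\,w^T, \tag{9}$$
$$\nu\sqrt t+\varepsilon\chi(t)(1+2/t)\,g(u)=\Sigma_k\langle w,u\rangle . \tag{10}$$
Introduce variables $\tau,\lambda,\alpha,\beta$ by
$$t=t_k+\kappa^3\tau,\qquad \nu=\kappa^4\lambda,\qquad g(u)=\alpha,\qquad \langle w,u\rangle=\kappa^5\beta .$$
By (8), inner solutions have $\tau,\lambda,\beta\to0$. The second equation of (7) and equation (10) become
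$$\tau=\frac{P_k(\Xi)-t_k}{\kappa^3},\qquad \lambda=\frac{\kappa^5\beta\,\Sigma_k(\Xi)-\varepsilon\chi(t)(1+2/t)\,\alpha}{\kappa^4\sqrt t}, \tag{11}$$
where
$$\Xi=\big(\kappa^4\lambda,\ \varepsilon\sqrt t\,\chi(t)\,\alpha,\ \kappa^5\sqrt t\,\beta\big).$$

Now regard $\tau,\lambda,\alpha,\beta$ as independent variables in a fixed bounded set. Since $\kappa\le t_k$, both functions
$$\frac{t}{t_k}\qquad\text{and}\qquad\frac{\chi(t)}{\chi(t_k)}=\exp\frac{\kappa^3\tau}{t\,t_k}$$
tend to $1$ in $C^\infty$. By (8), $\Xi=O(\kappa^4)$ in every $C^r$ norm. So the right sides of (11) are $O(\kappa)$ and $O(\kappa^{1/2})$ respectively, in every $C^r$ norm.

Fix a square containing $g(S^{a_j-1})\times\{0\}$ in its interior. By the contraction principle, for large $k$ and $(\alpha,\beta)$ in this square, (11) has a unique solution $(\tau,\lambda)\in[-1,1]^2$. This solution is smooth in $(\alpha,\beta)$ and tends to zero in $C^\infty$. In particular, an inner solution is determined by $u$.

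Substituting this solution into $\Sigma_k(\Xi)\chi(t_k)/\chi(t)$ gives a function $\psi_k(\alpha,\beta)$ that tends to $1$ in $C^\infty$. Multiplying $\psi_k-1$ by a fixed cutoff, equal to $1$ near $g(S^{a_j-1})\times\{0\}$, we may regard $\psi_k$ as defined on $\mathbb R^2$. Equation (9) becomes
$$\nabla g(u)=\psi_k\big(g(u),\kappa^{-5}\langle w,u\rangle\big)\,v_k^T,\qquad v_k=\frac{w}{\varepsilon\chi(t_k)} . \tag{12}$$
After passing to a subsequence there are two cases.

- *The vectors $v_k$ converge.* Put $r_k=\varepsilon\chi(t_k)\kappa^{-5}$, which tends to zero by (8). Put $\tilde\varphi_k(\alpha,\ell)=\psi_k(\alpha,r_k\ell)$. Then $\tilde\varphi_k\to1$ in $C^\infty$, and (12) says that $u\in Z(g,v_k,\tilde\varphi_k)$. For large $k$ there are at most $N^*(g)\le A$ solutions.

- *$|v_k|\to\infty$ and $v_k/|v_k|\to e$.* Divide (12) by $|v_k|$. Since $\kappa^{-5}w\to0$, the resulting equations converge in $C^\infty$ to $e^T=0$, which has two simple solutions. For large $k$ there are at most $2\le A$ solutions.

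Steps 3 and 5 prove $(*)$, and hence the proposition. ∎

**Conclusion of the proof of Theorem B.** We show by induction that
$$A(n)+38\le14\,n^\gamma\qquad(n\ge9). \tag{13}$$
The inequality $2n+38\le14n^\gamma$ holds at $n=9$ and at $n=30$, and hence between them by concavity. So (5) gives (13) for $9\le n\le30$.

For $n\ge31$, write $n-4=a_1+a_2+a_3$ with $9\le a_j\le n/3$. By Proposition 6 and the induction hypothesis,
$$A(n)+38\le2\max_j\big(A(a_j)+38\big)\le28\,(n/3)^\gamma=14\,n^\gamma .$$
For $2\le n\le8$, (5) already gives $A(n)\le14n^\gamma$. Since $N\le N^*$, the theorem follows from the correspondence in Section 2. ∎

**Proof of Corollary C.** Take the function $h_\varepsilon$ constructed in Proposition 6 with $a_1=a_2=a_3=m$. By (13),
$$N(h_\varepsilon)\le38+2A(m)\le28\,m^\gamma .$$
Choose a unit vector $X$ with $z_1=0$, and put $\mu=-1$ and $y=Dh_\varepsilon(X)+X$. Then $X$ is a critical point of $h_\varepsilon-\langle y,\cdot\rangle$. The Hessian there is the restriction of $D^2h_\varepsilon(X)+I$ to the tangent space.

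Since $F_1$ vanishes to infinite order at $0$, the kernel of this Hessian contains all $m$ directions of $z_1$. So for the body with support function $1+sh_\varepsilon$, the point $sy$ is a focal point of multiplicity at least $m$. ∎

## 6. What remains open

The conjecture remains undecided for $5\le n\le45$. We do not expect the threshold $46$ to be optimal.

For $n\ge3$, the least value of $N(K)$ over smooth convex bodies lies between $6$ and $14\,n^{\log_32}$. We do not know whether it tends to infinity. The proof of Theorem B uses functions that vanish to infinite order, and we do not know whether a bound of the form $O(n^{1-\epsilon})$ can be achieved by real-analytic bodies.

## References

1. V. I. Arnold, S. M. Gusein-Zade and A. N. Varchenko, *Singularities of Differentiable Maps*, Vol. I, Birkhäuser, 1985.
2. H. T. Croft, K. J. Falconer and R. K. Guy, *Unsolved Problems in Geometry*, Springer, 1991.
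3. G. Dimitroglou Rizell and J. D. Evans, Lagrangian surplusection phenomena, *SIGMA* 20 (2024), 109.
4. M. Golubitsky and V. Guillemin, *Stable Mappings and Their Singularities*, Springer, 1973.
5. A. Grebennikov and G. Panina, A note on the concurrent normal conjecture, *Acta Math. Hungar.* 167 (2022), 529–532.
6. E. Heil, Existenz eines 6-Normalenpunktes in einem konvexen Körper, *Arch. Math.* 32 (1979), 412–416; correction, 33 (1979), 496.
7. E. Heil, Concurrent normals and critical points under weak smoothness assumptions, *Ann. New York Acad. Sci.* 440 (1985), 170–178.
8. N. H. Kuiper, Double normals of convex bodies, *Israel J. Math.* 2 (1964), 71–80.
9. G. Lu, Bifurcations in Lagrangian systems and geodesics I, arXiv preprint, March 2026.
10. Y. Martinez-Maure, On the concurrent normals conjecture for convex bodies, *Mathematika* 68 (2022).
11. I. Nasonov, G. Panina and D. Siersma, Concurrent normals problem for convex polytopes and Euclidean distance degree, *Acta Math. Hungar.* 174 (2024), 522–538.
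12. J. Pardon, Concurrent normals to convex bodies and spaces of Morse functions, *Math. Ann.* 352 (2012), 55–71.
13. D. Siersma, Critical point theory for the distance function on PL-spaces, arXiv:2610.13297, 2026.
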